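\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\br}{\bar\rho}
\newcommand{\tu}{\tilde u}
\newcommand{\tp}{\tilde\psi}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathsf}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\curl}{curl}

\title{\bf The Korteweg--de Vries limit for internal waves\\ in continuously stratified shear flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\subsubsection*{Abstract}
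{\footnotesize
Since Benney's work of 1966, the Korteweg--de Vries (KdV) equation has been the standard model for long internal waves in a continuously stratified fluid. Its derivation from the Euler equations has remained formal. In the long-wave scaling, vertical shear produces a singular term in the energy balance, and the usual estimates break down well before the KdV time scale, even when there is no background current.

We justify the KdV approximation for the two-dimensional non-homogeneous incompressible Euler equations in a channel, around every smooth shear flow with Richardson number larger than $1/4$ and for every mode without a critical layer. Each $H^\infty$ solution of KdV is followed by exact solutions, on any bounded interval of KdV time, with an error quadratic in the amplitude. The initial data are well prepared, up to a perturbation of polynomial size. We use no viscosity, diffusivity, analyticity or Boussinesq approximation. The proof rests on a \emph{good unknown} formed by means of the mass equation. It uncovers a symmetric structure, for which Howard's stability argument can be carried out along each particle path of an unsteady flow.
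\par}

\paragraph*{\small 2020 Mathematics Subject Classification:}{\footnotesize 35Q35 (primary); 35Q53, 76B55, 76B70, 76E05 (secondary).}

\paragraph*{\small Keywords:}{\footnotesize internal waves; density variations; KdV approximation; good unknown; Miles--Howard condition.}

\section{Introduction}

This paper gives a rigorous derivation of the Korteweg--de Vries equation for internal waves in an ideal fluid whose density varies continuously with depth. We first recall where the model comes from.

\subsection{Long internal waves: the physical background}

A stably stratified ocean carries waves in its interior. They often have a length much larger than the depth, and they may travel over long distances as trains of solitary waves; see the review \cite{HM}.

Let $\br(z)>0$ and $U(z)$, for $0\le z\le1$, be the density and the horizontal velocity of the undisturbed fluid, and let $g>0$ be the gravity. An infinitesimal long wave of speed $c$ displaces the level lines of the density, called isopycnals, proportionally to a solution $\phi$ of
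\begin{equation}\label{eq:mode}
\big(\br\,(c-U)^2\phi'\big)'-g\br'\phi=0,\qquad \phi(0)=\phi(1)=0 .
\end{equation}
We call $(c,\phi)$ a \emph{mode} if $c\in\R\setminus U([0,1])$ and $\phi$ is a non-zero real solution of \eqref{eq:mode}. Benney \cite{Benney} found by a formal expansion that, when weak non-linearity and weak dispersion are in balance, the amplitude $A$ of a mode obeys
\begin{equation}\label{eq:kdv}
\p_\tau A+\alpha A\,\p_xA+\beta\,\p_x^3A=0,
\end{equation}
where
\begin{equation}\label{eq:coeff}
\alpha=\frac{3\int_0^1\br(c-U)^2(\phi')^3\dd z}{2\int_0^1\br(c-U)(\phi')^2\dd z},\qquad
\beta=\frac{\int_0^1\br(c-U)^2\phi^2\dd z}{2\int_0^1\br(c-U)(\phi')^2\dd z}.
\end{equation}
See also \cite{Benjamin,MR}. Such a description presupposes that the background flow is stable. The classical condition excluding growing normal modes is that of Miles \cite{Miles} and Howard \cite{Howard}, which we use in its strict form:
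\begin{equation}\label{eq:MH}
-g\,\br'(z)>\tfrac14\,\br(z)\,U'(z)^2\qquad\text{for all }z\in[0,1].
\end{equation}
It says that the Richardson number exceeds $1/4$. For $U\equiv0$ it reduces to $\br'<0$.

\subsection{Previous studies on long waves in stratified fluids}

For surface waves on a homogeneous irrotational fluid, the KdV approximation was justified by Craig \cite{Craig}, Kano and Nishida \cite{KN}, and Schneider and Wayne \cite{SW}. For two homogeneous layers, Lannes \cite{Lannes} developed a theory in which surface tension controls the Kelvin--Helmholtz instability. In both cases the dynamics reduces to equations on an interface. No such reduction exists for a continuous stratification, where vorticity is created throughout the fluid.

\emph{Steady} solitary waves in a continuous stratification were constructed long ago, see e.g.\ \cite{Kirch,BBT}. Much less is known about the evolution problem. The work closest to ours is that of Desjardins, Lannes and Saut \cite{DLS}, who studied the lifespan of solutions in the long-wave scaling without a current, and derived modal equations. Fradin \cite{Fradin} included a current, using isopycnal coordinates. These lifespans do not reach the KdV time scale. Bianchini and Duch\^ene \cite{BD} justified the hydrostatic approximation in the presence of a regularising diffusivity. Bianchini, Coti Zelati and Ertzbischoff \cite{BCE} showed that, without regularisation, that approximation can fail near stably stratified flows which violate \eqref{eq:MH}.

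Concerning condition \eqref{eq:MH} itself, Chumakova, Menzaque, Milewski, Rosales, Tabak and Turner \cite{CMMRTT} reinterpreted it as a hyperbolicity criterion for unsteady hydrostatic flows. Bedrossian, Bianchini, Coti Zelati and Dolce \cite{BBCD} proved long-time non-linear stability of the stratified Couette flow, for Gevrey perturbations and the Boussinesq system on $\mathbb T\times\R$.

To our knowledge, equation \eqref{eq:kdv} has not been justified for time-dependent, continuously stratified ideal flows, even for $U\equiv0$.

\subsection{The mathematical model and main result}

Our setting is the following.

\medskip\noindent\textbf{Domain.} The fluid fills the channel $\Omega=\R\times\,]0,1[$, whose walls are rigid.

\medskip\noindent\textbf{Background flow.} The functions $\br>0$ and $U$ belong to $C^\infty([0,1])$ and satisfy \eqref{eq:MH}. The current $U$ need not be small, monotone or convex.

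\medskip\noindent\textbf{Regime.} The waves have amplitude $\eps\ll1$, and the ratio of depth to wavelength is $\sqrt\eps$.

\subsubsection{The system of equations}

Write $u=(v,w)$ for the velocity, $\pi$ for the pressure, $D_t=\p_t+u\cdot\nabla$ and $\Pi=\mathrm{diag}(1,\eps)$. After the long-wave rescaling of $t$, $x$ and $w$, the Euler equations read
\begin{equation}\label{eq:euler}
\left\{\begin{aligned}
&D_t\rho=0,\\
&\rho\,G+\nabla\pi=0,\qquad G:=\Pi D_tu+(0,g),\\
&\nabla\cdot u=0,\qquad w|_{z=0,1}=0 .
\end{aligned}\right.
\end{equation}
The background flow $\big(\br,(U,0)\big)$ is a steady solution. The KdV time is $\tau=\eps t$, so we must control solutions for $t$ of order $1/\eps$.

\subsubsection{The singular shear term}\label{sss:loss}

Let $r$ and $\tu=(\tilde v,\tilde w)$ be perturbations of $\rho$ and $u$. Their natural energy is equivalent to $\int(r^2+\tilde v^2+\eps\tilde w^2)$, and its time derivative contains
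\begin{equation}\label{eq:bad}
\int_\Omega\rho\;\p_zv\;\tilde w\,\tilde v .
\end{equation}
If $\tilde w$ is recovered from the divergence constraint, this term loses a derivative. If $\tilde w$ is bounded by the energy, it gives the growth rate $\eps^{-1/2}\|\p_zv\|_{L^\infty}$. This rate is of order $\eps^{-1/2}$ when $U'\not\equiv0$. It is still of order $\eps^{1/2}$ when $U\equiv0$, because the wave creates its own shear. We need a rate of order $\eps$.

\subsubsection{Main result}

Set $\nabla^\perp=(\p_z,-\p_x)$, $H^\infty=\bigcap_kH^k$ and $L^2_\sigma=\nabla^\perp H^1_0(\Omega)$. The latter is the space of square integrable divergence-free fields tangent to the walls. We call $(\rho_0,u_0)$ a \emph{smooth datum} if
\[
\inf\rho_0>0,\qquad\rho_0-\br\in H^\infty\cap H^1_0,\qquad u_0-(U,0)\in H^\infty\cap L^2_\sigma .
\]

\begin{theorem}\label{th:main}
Assume \eqref{eq:MH} and let $(c,\phi)$ be a mode. Let $T>0$, and let $A$ be the solution of \eqref{eq:kdv}--\eqref{eq:coeff} with an arbitrary initial value $A_0\in H^\infty(\R)$. Define
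\[
\zeta^\eps=\eps A(\eps t,x-ct)\,\phi(z),\qquad
\rho^\eps_{\rm KdV}=\br-\br'\zeta^\eps,\qquad
u^\eps_{\rm KdV}=(U,0)+\nabla^\perp\big((c-U)\zeta^\eps\big).
\]
There is a family of smooth data $(\rho_0^\eps,u_0^\eps)$, defined for small $\eps$, with the following property. For each integer $k\ge15$ there are $\eps_k,C_k>0$ and an exponent $\nu_k$ such that, if $0<\eps\le\eps_k$ and $(\rho_0,u_0)$ is a smooth datum with
\begin{equation}\label{eq:data}
\|(\rho_0-\rho_0^\eps,\,u_0-u_0^\eps)\|_{H^k}\le\eps^{\nu_k},
\end{equation}
then the solution $(\rho,u)$ of \eqref{eq:euler} starting from $(\rho_0,u_0)$ exists and is smooth on $[0,T/\eps]$, and
\begin{equation}\label{eq:error}
\sup_{0\le t\le T/\eps}\big\|\big(\rho-\rho^\eps_{\rm KdV},\,u-u^\eps_{\rm KdV}\big)(t)\big\|_{H^k(\Omega)}\le C_k\,\eps^2 .
\end{equation}
\end{theorem}

We add three comments on this statement.

\begin{rem}
Neither $A_0$ nor $T$ is small, and any mode is allowed. In particular, when $\alpha\ne0$, every collision of KdV solitons is realised to leading order by exact solutions of the Euler equations. The error in \eqref{eq:error} has the order of the first neglected term of the expansion.
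\end{rem}

\begin{rem}
Under \eqref{eq:MH} there are infinitely many modes. Indeed, the form $\int_0^1\big(\br(c-U)^2(\phi')^2+g\br'\phi^2\big)$ is positive on $H^1_0$ for large $c$. For $c=\max U$ it is negative on infinitely many test functions with disjoint supports near a maximum point of $U$, because $1/4$ is the sharp constant in Hardy's inequality. Thus infinitely many eigenvalues cross zero as $c$ decreases to $\max U$.
\end{rem}

\begin{rem}
The data are well prepared. They agree with the KdV ansatz up to $O(\eps^2)$, but their higher order terms are prescribed by the construction of Subsection \ref{ss:approx}, up to the freedom \eqref{eq:data}. We do not treat arbitrary data of size $\eps$, which excite all the modes and the continuous spectrum of the shear flow at once. We have not optimised $\nu_k$.
\end{rem}

\subsection{Strategy of the proof}

\subsubsection{Estimates for the linearised equations}

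One step of our proof resembles an idea of Fanelli, Granero-Belinch\'on and Scrobogna \cite{FGS}, who met a loss of derivatives in non-homogeneous fluids with odd viscosity. They noticed that the mass equation turns the offending term into the material derivative of an expression in the density. It can then be absorbed into a good unknown, in their case $\curl(\rho u)-\Delta\rho$, and a hidden hyperbolic structure appears.

The term \eqref{eq:bad} can also be treated with a good unknown. Let $\omega=\p_zv-\eps\p_xw$, and let $e_1=(-\p_z\rho,\p_x\rho)$, which is tangent to the isopycnals. Our good unknown is
\begin{equation}\label{eq:theta}
\theta:=\rho\,\Pi\tu\cdot e_1+\rho\,\omega\,r .
\end{equation}
By the linearised mass equation and the vorticity equation of the underlying flow, the $e_1$ component of the linearised momentum equation becomes simply $D_t\theta+e_1\cdot\nabla q=0$, where $q$ is the pressure perturbation. The other component completes this to a symmetric system.

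The shear now acts through the constraint on the test field, which must be divergence-free in order to eliminate $q$. We construct such a field by averaging in time the push-forwards of $\tu$ by the flow, with the kernel of $(\gamma^2-\p_t^2)^{-1/2}$. Here $\gamma$ is the growth rate to be excluded. The resulting quadratic form involves no space derivative of the perturbation, so it can be studied on one particle path at a time. Its principal part is $\gamma$ times a form which is positive exactly under \eqref{eq:MH}. Thanks to \eqref{eq:theta}, the remainder is $O(\eps(1+\gamma))$. Hence we can take $\gamma$ of order $\eps$.

This choice of test field is a time-dependent version of Howard's substitution \cite{Howard}, and the positive form is akin to the wave action \cite{AM}. To leading order, $\theta$ is also proportional to Alinhac's good unknown \cite{Alinhac} for the passage to isopycnal coordinates.

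\subsubsection{The rest of the proof of Theorem \ref{th:main}}

The linear estimate has the correct exponential rate but loses a fixed power of $\eps$. As in Grenier's method \cite{Grenier}, we compensate for this with a very accurate approximate solution. On the whole line, the correctors of a power series expansion need not decay in $x$, since the wave sheds long tails. We therefore solve the non-resonant part of the equations exactly, in a class which allows such tails, and gain a factor $\eps^{1/2}$ at each step. To estimate derivatives of the error, we first differentiate along isopycnals, in the spirit of Chemin's tangential regularity \cite{Chemin}, and then recover vertical derivatives from transport equations.

\subsection*{Organisation of the paper}

Section \ref{s:tools} contains commutator estimates in the time variable and some classical facts. Section \ref{s:lin} proves the linear stability estimate. Section \ref{s:long} studies the linear long-wave system. In Section \ref{s:proof} we build the approximate solution and prove Theorem \ref{th:main}.

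\subsection*{Notation}

We set $\curl f=\p_zf_1-\p_xf_2$ and $\{f,h\}=\p_xf\,\p_zh-\p_zf\,\p_xh$. If $u=\nabla^\perp\psi$, then
\[
u\cdot\nabla f=\{f,\psi\},\qquad D_t\{f,h\}=\{D_tf,h\}+\{f,D_th\},\qquad \curl(\Pi D_tu)=D_t\omega,
\]
where $\omega=\curl\Pi u$. We put $\bar\psi(z)=\int_0^zU$. Primes denote $z$-derivatives and $[P,Q]=PQ-QP$. The $C^j$ norm is the supremum of all derivatives of order at most $j$, time derivatives included. Constants never depend on $\eps$ or $\gamma$, and $X\lesssim Y$ means $X\le CY$.

\section{Tools}\label{s:tools}

\subsection{Commutator estimates in time}

Here $\la\cdot,\cdot\ra$ and $|\cdot|$ denote the scalar product and the norm of the real space $L^2(\R_t)$. For $\gamma>0$ define the Fourier multipliers
\[
s=\gamma+\p_t,\quad s^*=\gamma-\p_t,\quad \lambda=(\gamma^2-\p_t^2)^{1/2},\quad M=s\lambda^{-1},\quad\Lambda=1+\lambda,
\]
and the norms $|y|_\pm=|\Lambda^{\pm1/2}y|$. The operator $M$ is unitary, and
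\begin{equation}\label{eq:alg}
s^*M=\lambda,\qquad M+M^*=2\gamma\lambda^{-1},\qquad \gamma\lambda^{-1}\le(1+\gamma)\Lambda^{-1}\le1 .
\end{equation}
We use Calder\'on's commutator theorem \cite{Calderon,CM}: for every Lipschitz function $F$ on $\R$, bounded or not,
\begin{equation}\label{eq:calderon}
\big|[F,\lambda]y\big|\le C\,\|\p_tF\|_{L^\infty}|y| .
\end{equation}
For $\gamma=1$ this is the statement for a pseudo-differential operator of order one. By scaling, $C$ does not depend on $\gamma$.

\begin{lemma}\label{l:comm}
Let $f$ be real with $\|f\|_{W^{1,\infty}(\R)}\le1$. Let $F$ be a primitive of $f$ and set $\mc C_f=s^*[F,M]$. Then, with absolute constants,
\begin{gather}
|fy|_\pm\lesssim|y|_\pm,\qquad \big|[f,M]y\big|_+\lesssim|y|_-,\qquad |\mc C_fy|_+\lesssim(1+\gamma)|y|_-,\label{eq:c1}\\
\big|\la fy_1,M^\sharp y_2\ra+\la fy_2,M^\sharp y_1\ra\big|\lesssim(1+\gamma)|y_1|_-|y_2|_-\quad\text{for }M^\sharp\in\{M,M^*\}.\label{eq:c2}
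\end{gather}
Moreover, $\mc C_1=-\gamma\lambda^{-1}$.
\end{lemma}

\begin{proof}
We have $|\Lambda(fy)|\le|fy|+|s(fy)|\lesssim|\Lambda y|$. Interpolation and duality give the first bound in \eqref{eq:c1}.

For the other two we use a classical inequality of Heinz type. Let $B$ and $H$ be bounded on $L^2$, with $\Lambda B+B\Lambda=H$ in the sense of forms on $H^1$. Differentiating $\la Be^{-\mu\Lambda}y_1,e^{-\mu\Lambda}y_2\ra$ with respect to $\mu$, we get
\begin{equation}\label{eq:heinz}
|\la By_1,y_2\ra|=\Big|\int_0^\infty\la He^{-\mu\Lambda}y_1,e^{-\mu\Lambda}y_2\ra\dd\mu\Big|\le\tfrac12\|H\|\,|y_1|_-|y_2|_- .
\end{equation}
From $M\lambda=\lambda M=s$ and $[f,s]=-(\p_tf)$ we find
\[
\lambda[f,M]+[f,M]\lambda=-2(\p_tf)-M[f,\lambda]-[f,\lambda]M .
\]
The right-hand side is bounded by \eqref{eq:calderon}, so \eqref{eq:heinz} applies to $B=[f,M]$.

Next, $s^*F=Fs^*-f$ gives $\mc C_f=[F,\lambda]-fM$, which is bounded by \eqref{eq:calderon}. Since $[F,\lambda^2]=2f\p_t+(\p_tf)$, we obtain on Schwartz functions
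\begin{equation}\label{eq:sylv}
\lambda\,\mc C_f+\mc C_f\,\lambda=[F,\lambda^2]-2fs+[f,\lambda]M=(\p_tf)-2\gamma f+[f,\lambda]M .
\end{equation}
This operator has norm $\lesssim1+\gamma$, and \eqref{eq:heinz} gives the last bound in \eqref{eq:c1}. As $\mc C_1$ is a Fourier multiplier, \eqref{eq:sylv} also gives its value.

Finally, \eqref{eq:c2} follows from \eqref{eq:alg}, \eqref{eq:c1} and the identities
\[
M^*f+fM=2\gamma\lambda^{-1}f+[f,M],\qquad Mf+fM^*=2\gamma f\lambda^{-1}-[f,M].\qedhere
\]
\end{proof}

\subsection{Elliptic estimates and classical Cauchy theory}

\begin{lemma}\label{l:ell}
Let $k\ge3$, $\rho\ge\frac12\min\br$ and $\|\rho-\br\|_{H^k}\le1$. There is $\nu=\nu(k)$ such that, if $y\in L^2_\sigma$ and $\rho\Pi y+\nabla q=f$, then
\[
\|y\|_{H^j}+\|\nabla q\|_{H^j}\lesssim\eps^{-\nu}\|f\|_{H^j},\qquad0\le j\le k-1 .
\]
\end{lemma}

\begin{proof}
Write $y=\nabla^\perp\chi$ with $\chi\in H^1_0$. Then $\p_z(\rho\,\p_z\chi)+\eps\p_x(\rho\,\p_x\chi)=\curl f$. The Poincar\'e inequality holds in $\Omega$, so testing with $\chi$ gives the case $j=0$. For $j\geq1$ one argues by induction, differentiating in $x$ and recovering the $z$-derivatives from the equation. Each step loses a fixed power of $\eps$.
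\end{proof}

We also use two classical existence results.

First, for fixed $\eps$ and every smooth datum, \eqref{eq:euler} has a unique maximal solution with $(\rho-\br,u-(U,0))\in C^\infty([0,T^*[\,;H^\infty)$. If $T^*<\infty$, the $H^3$ norm of this perturbation is unbounded. This is the usual local theory of the non-homogeneous Euler equations, see \cite{BV}, and \cite{DLS,Fradin} for the channel. The background flow only adds terms with smooth bounded coefficients. The condition $\rho=\br$ on the walls is propagated, since $u$ is tangent to them.

Second, \eqref{eq:kdv} is globally well-posed in $H^\infty(\R)$, see \cite{BS}. Its linearisation at such a solution is well-posed in every $H^k(\R)$, by the energy method.

\section{Estimates for the linearised equations}\label{s:lin}

We linearise around flows defined for all times. They solve the mass equation exactly, and the momentum equation only approximately.

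\begin{definition}\label{d:adm}
A pair $(\rho,\psi)\in C^4(\R\times\overline\Omega)$, with velocity $u=\nabla^\perp\psi$, is \emph{$C_0$-admissible} if $\psi=\bar\psi$ on the walls and
\[
\|(\rho-\br,\psi-\bar\psi)\|_{C^4}\le C_0\eps,\qquad D_t\rho=0,\qquad \|\mc R\|_{C^1}\le C_0\eps^2,\quad\text{where }\mc R:=\curl(\rho G).
\]
\end{definition}

The linearised system for $W=(r,\tu)$, with source $F=(f_0,f)$, is
\begin{equation}\label{eq:lin}
\left\{\begin{aligned}
&D_tr+\tu\cdot\nabla\rho=f_0,\\
&\mc M+\nabla q=f,\qquad \mc M:=\rho\,\Pi\big(D_t\tu+\tu\cdot\nabla u\big)+rG,\\
&\tu(t)\in L^2_\sigma .
\end{aligned}\right.
\end{equation}

\begin{theorem}\label{th:lin}
Assume \eqref{eq:MH} and fix $C_0$. There are $\eps_0,K,C>0$ such that, for $\eps\le\eps_0$ and every $C_0$-admissible flow, the solutions of \eqref{eq:lin} satisfy
\[
\|W(t)\|_{L^2}\le C\eps^{-9}e^{K\eps t}\Big(\|W(0)\|_{L^2}+\|F\|_{L^2([0,t]\times\Omega)}\Big)\qquad\text{for all }t\ge0 .
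\]
\end{theorem}

The proof has four steps. We derive a rough bound, rewrite $\mc M$ in terms of the good unknown, prove a coercivity inequality on each particle path, and integrate it over the paths.

\subsection{A rough estimate}

Let $X_{t,t'}$ be the flow of $u$ from time $t'$ to time $t$. It preserves the area and the walls. The push-forward $(X_{t,t'})_*$ of vector fields thus acts on stream functions by composition, and maps $L^2_\sigma$ onto itself. Set
\[
\mc Ly=D_ty-y\cdot\nabla u .
\]
Then $\p_t\big((X_{0,t})_*y\big)=(X_{0,t})_*\mc Ly$. In particular $\mc L\tu\in L^2_\sigma$, and
\[
\rho\,\Pi\,\mc L\tu+\nabla q=f-rG-2\rho\,\Pi(\tu\cdot\nabla u).
\]
By the Lax--Milgram lemma on $L^2_\sigma$, this determines $\mc L\tu$, and
\begin{equation}\label{eq:rough}
\|D_tW\|_{L^2}\lesssim\eps^{-1}\big(\|W\|_{L^2}+\|F\|_{L^2}\big).
\end{equation}
After pulling back by the flow, \eqref{eq:lin} is therefore a linear ordinary differential equation in $L^2\times L^2_\sigma$. Its Cauchy problem has a unique global solution, and the growth rate in $L^2$ is at most $C/\eps$.

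\subsection{The good unknown}

In this subsection $f_0=0$. For small $\eps$, the function $n=-\p_z\rho$ is bounded below by a positive constant. Define
\[
e_1=(n,\p_x\rho),\qquad e_2=(0,1/n),\qquad\sigma=\p_zv/n^2 .
\]
Then $\det(e_1,e_2)=1$, $e_1\cdot\nabla\rho=0$ and $e_2\cdot\nabla\rho=-1$. Differentiating $D_t\rho=0$, we find
\begin{equation}\label{eq:frame}
\mc Le_1=0,\qquad\mc Le_2=-\sigma e_1 .
\end{equation}
Write $\tu=a\,e_1+b\,e_2$ and $a_*=a+\sigma r$. The linearised mass equation becomes
\begin{equation}\label{eq:mass}
D_tr=b .
\end{equation}
We introduce the coefficients
\begin{gather*}
P=\rho\big(n^2+\eps(\p_x\rho)^2\big),\qquad h=\eps\rho\,\p_x\rho/n,\qquad S=\rho/n^2,\\
\delta=\rho\omega-\sigma P=-\eps\rho\big(\p_xw+\sigma(\p_x\rho)^2\big),\qquad N=G\cdot e_2+\sigma\delta-D_t(\sigma h).
\end{gather*}
With this notation, $\rho\Pi\tu\cdot e_1=Pa+hb$ and $\rho\Pi\tu\cdot e_2=ha+\eps Sb$.

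\begin{lemma}\label{l:good}
The function $\theta$ defined in \eqref{eq:theta} equals $Pa_*+hb+\delta r$, and
\begin{equation}\label{eq:good}
\mc M\cdot e_1=D_t\theta-\mc Rr,\qquad
\mc M\cdot e_2=D_t(ha_*+\eps Sb)-\delta a_*+Nr .
\end{equation}
\end{lemma}

\begin{proof}
The expression for $\theta$ follows from the definitions. For any vector field $y$, the product rule and $D_t\rho=0$ give
\[
\mc M\cdot y=D_t(\rho\Pi\tu\cdot y)-\rho\Pi\tu\cdot\mc Ly+\rho\omega\det(y,\tu)+r\,G\cdot y .
\]
Take $y=e_1$. By \eqref{eq:mass}, $\det(e_1,\tu)=b=D_tr$. Expanding the curl in the definition of $\mc R$, we get $G\cdot e_1=D_t(\rho\omega)-\mc R$. The last two terms thus add up to $D_t(\rho\omega r)-\mc Rr$, which proves the first identity.

For $y=e_2$ we obtain, using \eqref{eq:frame},
\[
\mc M\cdot e_2=D_t(ha+\eps Sb)+\sigma hb-\delta a+r\,G\cdot e_2 .
\]
Substituting $a=a_*-\sigma r$ and using \eqref{eq:mass} again gives the second identity.
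\end{proof}

\subsection{Coercivity along a particle path}

Fix a particle path, and let $z_0$ be its height at $t=0$. We regard the coefficients as functions of $t\in\R$ along this path. The density is constant on the path, $\rho=\br+O(\eps)$ and $\br'<0$. Hence the height stays within $C\eps$ of $z_0$ for all times. Since moreover $w=O(\eps)$, we have, in $W^{1,\infty}(\R)$ and uniformly with respect to the path,
\begin{equation}\label{eq:sizes}
(P,S,N,\sigma)=(P_0,S_0,N_0,\sigma_0)+O(\eps),\qquad (h,\delta,\mc R)=O(\eps^2).
\end{equation}
Here $P_0=\br(\br')^2$, $S_0=\br/(\br')^2$, $N_0=-g/\br'$ and $\sigma_0=U'/(\br')^2$, all evaluated at $z_0$. Condition \eqref{eq:MH} is exactly
\begin{equation}\label{eq:MH2}
P_0\sigma_0^2<4N_0 .
\end{equation}

Let $\Sigma$ be a primitive of $\sigma$. The operator $\lambda^{-1}$ is the convolution with $\ms k(\gamma t)$, where $\ms k$ is a positive, integrable and exponentially decaying Bessel kernel. Hence $[\Sigma,\lambda^{-1}]$ is bounded on $L^2$.

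\begin{prop}\label{p:coerc}
There are $K\ge1$ and $c_0,\eps_0>0$, independent of the path, such that the following holds for $\eps\le\eps_0$ and $\gamma\ge K\eps$. Given $a\in H^1(\R)$ and $r\in H^2(\R)$, set $b=sr$, $a_*=a+\sigma r$, $\theta=Pa_*+hb+\delta r$ and
\begin{equation}\label{eq:xi}
\xi_1=\lambda^{-1}a+[\Sigma,\lambda^{-1}]b,\qquad\xi_2=\lambda^{-1}b .
\end{equation}
Then
\[
\mc B:=\la s\theta-\mc Rr,\xi_1\ra+\la s(ha_*+\eps Sb)-\delta a_*+Nr,\xi_2\ra\ge c_0\,\gamma\,\mc N^2,
\]
where $\mc N^2=|\lambda^{-1/2}a_*|^2+|\lambda^{-1/2}r|^2+\eps|\lambda^{-1/2}b|^2$.
\end{prop}

\begin{proof}
By density we may assume that $a$ and $r$ are smooth and compactly supported. Since $a-\Sigma b=a_*-s(\Sigma r)$, we have $\xi_1=\lambda^{-1}a_*+[\Sigma,M]r$. Therefore
\[
s^*\xi_1=M^*a_*+\mc C_\sigma r,\qquad\xi_2=Mr,\qquad s^*\xi_2=M^*b .
\]
Moving $s$ to the other side of the scalar products, we get $\mc B=\mc B_1+\dots+\mc B_4$, with
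\begin{align*}
\mc B_1&=\la Pa_*,M^*a_*\ra+\la Nr,Mr\ra+\eps\la Sb,M^*b\ra,&\mc B_2&=\la\theta,\mc C_\sigma r\ra,\\
\mc B_3&=\la hb,M^*a_*\ra+\la ha_*,M^*b\ra-\la[\delta,M]r,a_*\ra,&\mc B_4&=-\la\mc Rr,\xi_1\ra .
\end{align*}
We write $\simeq$ for equality up to an error $O\big(\eps(1+\gamma)\mc N^2\big)$. We shall use \eqref{eq:sizes}, Lemma \ref{l:comm} and the bound $|a_*|_-+|r|_-+\sqrt\eps\,|b|_-\lesssim\mc N$.

By \eqref{eq:c2}, we may freeze the coefficients in $\mc B_1$. Then \eqref{eq:alg} gives
\[
\mc B_1\simeq\gamma\Big(P_0|\lambda^{-1/2}a_*|^2+N_0|\lambda^{-1/2}r|^2+\eps S_0|\lambda^{-1/2}b|^2\Big).
\]
Next, $\mc C_\sigma=-\sigma_0\gamma\lambda^{-1}+\mc C_{\sigma-\sigma_0}$ and $|\theta-P_0a_*|_-\lesssim\eps\mc N$. From \eqref{eq:alg} and \eqref{eq:c1} we deduce
\[
\mc B_2\simeq-\gamma P_0\sigma_0\la\lambda^{-1/2}a_*,\lambda^{-1/2}r\ra .
\]
As $h$ and $\delta$ are $O(\eps^2)$, estimates \eqref{eq:c1} and \eqref{eq:c2} give $\mc B_3\simeq0$.

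For $\mc B_4$, note that $\Lambda\ge1+\gamma$ implies $|\mc C_\sigma r|_-\le(1+\gamma)^{-1}|\mc C_\sigma r|_+\lesssim|r|_-$. Thus $|s^*\xi_1|_-\lesssim\mc N$. Since $\Lambda\le(1+\gamma^{-1})\lambda$, it follows that $|\xi_1|_+\lesssim(1+\gamma^{-1})\mc N$. As $\gamma\ge\eps$,
\[
|\mc B_4|\lesssim\eps^2(1+\gamma^{-1})\mc N^2\lesssim\eps\mc N^2 .
\]

By \eqref{eq:MH2}, the form $P_0y_1^2-P_0\sigma_0y_1y_2+N_0y_2^2$ is positive definite, uniformly for $z_0\in[0,1]$. Hence $\mc B\ge\big(2c_0\gamma-C\eps(1+\gamma)\big)\mc N^2$ for some $c_0>0$. It remains to choose $K$ large and $\eps_0$ small.
\end{proof}

\begin{rem}
The term $\mc B_4$ is the only one in which $\xi_1$ appears undifferentiated, and it costs a factor $\gamma^{-1}$. The cancellation in Lemma \ref{l:good} is what makes its coefficient $O(\eps^2)$.
\end{rem}

\subsection{Closing the estimates}

We now prove Theorem \ref{th:lin}. Set $\|W\|_\gamma=\|e^{-\gamma t}W\|_{L^2(\R_+\times\Omega)}$.

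\paragraph{An a priori bound.} Let $W$ solve \eqref{eq:lin} on $\R_+$ with $W(0)=0$, and let $\gamma\ge K\eps$. We claim that, if $\|W\|_\gamma$ and $\|F\|_\gamma$ are finite, then
\begin{equation}\label{eq:weighted}
\|W\|_\gamma\le C\eps^{-7}\|F\|_\gamma .
\end{equation}

Suppose first that $f_0=0$. Extend $W$ and $F$ by zero for $t<0$ and multiply them by $e^{-\gamma t}$, keeping the same names. Along particle paths, this replaces $D_t$ by $s$ in \eqref{eq:lin}, \eqref{eq:rough}, \eqref{eq:mass} and \eqref{eq:good}. Let $\|\cdot\|$ be the norm of $L^2(\R\times\Omega)$. By \eqref{eq:rough}, $W$ belongs to $H^1(\R)$ on almost every path. Since $sr=b$, we also have $r\in H^2(\R)$ there.

Consider the test field
\[
\xi(t)=\int_\R\ms k\big(\gamma(t-t')\big)\,(X_{t,t'})_*\tu(t')\dd t' .
\]
By \eqref{eq:frame}, on each path,
\[
(X_{t,t'})_*\tu(t')=\Big(a(t')+\big(\Sigma(t)-\Sigma(t')\big)b(t')\Big)e_1(t)+b(t')\,e_2(t).
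\]
Thus $\xi=\xi_1e_1+\xi_2e_2$, with components given by \eqref{eq:xi}. Young's inequality yields
\[
\|\xi\|\lesssim(\gamma^{-1}+\gamma^{-2})\|\tu\|\lesssim\eps^{-2}\|W\| .
\]
Moreover $\xi(t)\in L^2_\sigma$, so $\xi$ is orthogonal to $\nabla q$.

We test the momentum equation with $\xi$ and compute the integral path by path, denoting by $\dd y$ the area measure on the initial positions. Lemma \ref{l:good} and Proposition \ref{p:coerc} give
\[
c_0\gamma\int_\Omega\mc N^2\dd y\le\int_\Omega\mc B\dd y=\iint f\cdot\xi\lesssim\eps^{-2}\|f\|\,\|W\| .
\]
On each path we have $|W|_-^2\lesssim\eps^{-1}\mc N^2$ by \eqref{eq:c1}, and also $|W|^2\le|W|_-\big(|W|+|sW|\big)$. Integrating and using \eqref{eq:rough}, we obtain
\[
\|W\|^2\lesssim\eps^{-3}\big(\|f\|\,\|W\|\big)^{1/2}\big(\|W\|+\|f\|\big).
\]
Hence $\|W\|\lesssim\eps^{-6}\|f\|$.

For a general $f_0$, we return to the unweighted functions. Let $r_0$ solve $D_tr_0=f_0$ with $r_0(0)=0$, so that $\|r_0\|_\gamma\le\gamma^{-1}\|f_0\|_\gamma$. The pair $(r-r_0,\tu)$ solves \eqref{eq:lin} with source $(0,f-r_0G)$. This proves \eqref{eq:weighted}.

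\paragraph{Finiteness of the weighted norm.} Call $\gamma$ \emph{regular} if every solution with $W(0)=0$ and $\|F\|_\gamma<\infty$ has $\|W\|_\gamma<\infty$. By \eqref{eq:rough}, all large $\gamma$ are regular.

Let $\gamma\ge K\eps$ be regular, let $\mu>0$, and suppose that $W(0)=0$ and $\|F\|_{\gamma-\mu}<\infty$. The function $W^\sharp=e^{\mu t}W$ solves \eqref{eq:lin} with source $e^{\mu t}F+\mu\,(r^\sharp,\rho\Pi\tu^\sharp)$. If $\mu\le c_1\eps^7$, with $c_1$ small, then \eqref{eq:weighted} and a Neumann series give a solution of this last problem with finite $\|\cdot\|_\gamma$ norm. By uniqueness for the Cauchy problem it equals $W^\sharp$. So $\gamma-\mu$ is regular. After finitely many such steps, $K\eps$ is regular.

\paragraph{End of the argument.} Fix $t>0$, set $F=0$ after time $t$, and let $\mc I=\|W(0)\|_{L^2}+\|F\|_{L^2([0,t]\times\Omega)}$. By \eqref{eq:rough},
\begin{equation}\label{eq:rough2}
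\frac{\mathrm d}{\mathrm dt}\|W\|_{L^2}^2\lesssim\eps^{-1}\big(\|W\|_{L^2}^2+\|F\|_{L^2}^2\big).
\end{equation}
Hence $\|W\|_{L^2}\lesssim\eps^{-1/2}\mc I$ on $[0,\eps]$. Let $\vartheta$ be smooth, with $\vartheta(0)=0$ and $\vartheta=1$ on $[1,\infty[$. The function $\vartheta(\cdot/\eps)W$ has zero initial value, and its source has $L^2$ norm $\lesssim\eps^{-1}\mc I$. Estimate \eqref{eq:weighted} with $\gamma=K\eps$ gives
\[
\|W\|_{L^2([0,t]\times\Omega)}\lesssim\eps^{-8}e^{K\eps t}\,\mc I .
\]
Integrating \eqref{eq:rough2} completes the proof of Theorem \ref{th:lin}. \qed

\section{Analysis of the linear long-wave system}\label{s:long}

System \eqref{eq:euler} is invariant under horizontal Galilean transformations. From now on we replace $x$ by $x-ct$ and $U$ by $U-c$. Thus \emph{$c=0$ and $U$ does not vanish on $[0,1]$}.

\subsection{Structure of the equations}

Write $\rho=\br+\varrho$ and $\psi=\bar\psi+\varphi$. We regard $V=(\varrho,\varphi)$ as a function of $(\tau,x,z)$, where $\tau=\eps t$. System \eqref{eq:euler} is equivalent to $\mc E(V):=\big(D_t\rho,\curl(\rho G)\big)=0$, and
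\begin{equation}\label{eq:E}
\mc E(V)=\eps\,\ms J\,\p_\tau V+\ms L\,\p_xV+\ms Q(V,\p_xV)+\eps\,\ms D\,\p_x^3V+\ms H(V).
\end{equation}
The first four operators act only in the variable $z$:
\begin{align*}
\ms JV&=\big(\varrho,\ (\br\varphi')'\big),\qquad\ms DV=(0,\ \br U\varphi),\\
\ms LV&=\Big(U\varrho-\br'\varphi,\ \big(\br(U\varphi'-U'\varphi)\big)'-g\varrho\Big),\\
\ms Q(V,V_1)&=\Big(\varrho_1\varphi'-\varrho'\varphi_1,\ \big(\varrho(U\varphi_1'-U'\varphi_1)+\br(\varphi'\varphi_1'-\varphi''\varphi_1)\big)'\Big).
\end{align*}
The first component of $\ms H(V)$ is zero. The second is
\[
\p_z\Big(\varrho\big(\eps\p_\tau\varphi'+\{\varphi',\varphi\}\big)\Big)
+\eps\p_x\Big(\varrho U\p_x^2\varphi+(\br+\varrho)\big(\eps\p_\tau\p_x\varphi+\{\p_x\varphi,\varphi\}\big)\Big).
\]
Each of its terms is, up to a smooth coefficient,
\begin{equation}\label{eq:H}
\eps^j\text{ times a product of }d\ge1\text{ derivatives of }V,\text{ with }j+d\ge3 .
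\end{equation}

For $j\ge1$, let $\mc X^j$ be the space of $V\in H^j(0,1)\times H^{j+2}(0,1)$ vanishing at $z=0,1$. Let $\mc Y^j$ be the space of $F\in H^j(0,1)^2$ whose first component vanishes at $z=0,1$. Then $\ms J:\mc X^j\to\mc Y^j$ is an isomorphism and $\ms L:\mc X^j\to\mc Y^j$ is bounded. If $V$ vanishes on the walls, so does the first component of every term in \eqref{eq:E}.

For $\kappa\in\mathbb C\setminus U([0,1])$, the equation $(\ms L-\kappa\ms J)V=F$ is equivalent to
\begin{equation}\label{eq:TG}
\begin{gathered}
\varphi=-(U-\kappa)\chi,\qquad\varrho=-\br'\chi+\frac{F_1}{U-\kappa},\qquad\chi(0)=\chi(1)=0,\\
-\big(\br(U-\kappa)^2\chi'\big)'+g\br'\chi=F_2+\frac{gF_1}{U-\kappa}.
\end{gathered}
\end{equation}
For $\kappa=0$ this is a regular Sturm--Liouville problem, whose kernel is spanned by $\phi$. Hence $\ker\ms L$ is spanned by $\Phi$, and the range of $\ms L$ is $\ker\ell$, where
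\[
\Phi=(-\br'\phi,\,-U\phi),\qquad\ell(F)=\int_0^1\Big(F_2+\frac{gF_1}U\Big)\phi\dd z .
\]

\begin{lemma}\label{l:coeff}
We have $\ell(\ms J\Phi)\ne0$. Moreover, with $\alpha$ and $\beta$ as in \eqref{eq:coeff},
\[
\ell\big(\ms Q(\Phi,\Phi)\big)=\alpha\,\ell(\ms J\Phi),\qquad\ell(\ms D\Phi)=\beta\,\ell(\ms J\Phi).
\]
\end{lemma}

\begin{proof}
Using \eqref{eq:mode} and integrating by parts,
\[
\ell(\ms J\Phi)=\int_0^1\Big(\br(U\phi)'\phi'+\br U^2\phi'(\phi/U)'\Big)\dd z=2\int_0^1\br U(\phi')^2\dd z\ne0 .
\]
Also $\ell(\ms D\Phi)=-\int_0^1\br U^2\phi^2$, which gives $\beta$.

To find $\alpha$, take a small function $B(x)$ and define a steady flow by
\[
(\rho,\psi)\big(x,y+B(x)\phi(y)\big)=(\br,\bar\psi)(y).
\]
It corresponds to $V=B\Phi+B^2\Phi_2+O(B^3)$, with $\Phi_2$ vanishing on the walls. We evaluate $\mc E(V)$ at $\eps=0$ in two ways. By \eqref{eq:E}, it equals
\[
B\p_xB\,\big(2\ms L\Phi_2+\ms Q(\Phi,\Phi)+O(B)\big).
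\]
On the other hand, its first component is zero. In the variables $(x,y)$ we have $v=U/(1+B\phi')$, so its second component is
\[
\frac{\p_xB}{1+B\phi'}\bigg(-\Big(\frac{\br U^2\phi'}{(1+B\phi')^3}\Big)'+g\br'\phi\bigg)
=B\p_xB\,\Big(3\big(\br U^2(\phi')^2\big)'+O(B)\Big).
\]
Comparing the two expressions and applying $\ell$, we get $\ell(\ms Q(\Phi,\Phi))=-3\int_0^1\br U^2(\phi')^3$.
\end{proof}

\subsection{The non-resonant problem}

We consider families of functions on $[0,T]\times\Omega$, indexed by $\eps\in\,]0,1]$. For $m\in\R$, we write
\begin{align*}
f\in\mc S^m&\quad\text{if }\|f\|_{H^j([0,T]\times\Omega)}\le C_j\,\eps^m\text{ for all }j,\\
f\in\mc T^m&\quad\text{if }f\in\mc S^{m-1}\text{ and }\p_xf\in\mc S^m .
\end{align*}
If $f\in\mc T^m$, all its derivatives are $O(\eps^{m-1/2})$ in $L^\infty$. This follows from the inequality $\|f\|_{L^\infty_x}^2\le\|f\|_{L^2_x}\|\p_xf\|_{L^2_x}$ and the Sobolev embedding in $(\tau,z)$. Consequently
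\begin{equation}\label{eq:prod}
\mc S^m\cdot\mc S^{m'}\subset\mc S^{m+m'},\qquad\mc T^m\cdot\mc S^{m'}\subset\mc S^{m+m'-1/2}.
\end{equation}

\begin{prop}\label{p:nonres}
Let $F\in\mc S^m$ satisfy $\ell(F)\equiv0$, and $F_1=0$ on the walls. Then there is $V\in\mc T^m$, vanishing on the walls, such that $\eps\ms J\p_\tau V+\ms L\p_xV=F$.
\end{prop}

\begin{proof}
\textbf{Step 1: Howard's estimate.} Let $\kappa$ be non-real and belong to a bounded set. In \eqref{eq:TG}, put $\chi=(U-\kappa)^{-1/2}y$, multiply the equation by $(U-\kappa)^{-1/2}\bar y$ and integrate. The left-hand side becomes
\[
\int_0^1\Big(\br(U-\kappa)|y'|^2-\br U'\,\mathrm{Re}(y'\bar y)+\frac{g\br'+\br(U')^2/4}{U-\kappa}\,|y|^2\Big)\dd z .
\]
Its imaginary part is
\[
-\mathrm{Im}\,\kappa\int_0^1\Big(\br|y'|^2+\frac{-g\br'-\br(U')^2/4}{|U-\kappa|^2}\,|y|^2\Big)\dd z .
\]
By \eqref{eq:MH} and the Poincar\'e inequality, $\|y\|_{H^1}\lesssim|\mathrm{Im}\,\kappa|^{-5/2}\|F\|_{L^2}$. By the Fredholm alternative, \eqref{eq:TG} is uniquely solvable. Higher derivatives of $\chi$ are read off the equation, each at the cost of a power of $|\mathrm{Im}\,\kappa|^{-1}$. Hence, for some exponents $\mu_j$, the bounded operator $\ms K=\ms L\ms J^{-1}$ on $\mc Y^j$ satisfies
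\begin{equation}\label{eq:res1}
\|(\ms K-\kappa)^{-1}\|\lesssim|\mathrm{Im}\,\kappa|^{-\mu_j}.
\end{equation}

\textbf{Step 2: removing the mode.} The kernel of $\ms K$ is spanned by $\ms J\Phi$, and its range is $\mc Y_0^j=\mc Y^j\cap\ker\ell$. By Lemma \ref{l:coeff}, these two spaces are complementary. So $\ms K$ is invertible on $\mc Y^j_0$, and its resolvent preserves this space. We use this invertibility for small $|\kappa|$, a Neumann series for large $|\kappa|$, and \eqref{eq:res1} in between. For all non-real $\kappa$, we obtain
\begin{equation}\label{eq:res2}
\|(\ms K-\kappa)^{-1}\|_{\mc Y_0^j\to\mc Y_0^j}\lesssim\frac1{1+|\kappa|}\Big(\frac{|\kappa|}{|\mathrm{Im}\,\kappa|}\Big)^{\mu_j}.
\end{equation}

\textbf{Step 3: Fourier transform.} Extend $F$ to $\tau\in\R$, with support in a fixed compact interval, by Seeley's extension operator in $\tau$. This preserves all the assumptions on $F$. Let $\widehat F$ and $\widehat V$ be the Fourier transforms of $e^{-\tau}F$ and $e^{-\tau}V$ in $(\tau,x)$, with dual variables $(\eta_0,\eta_1)$. For $\eta_1\ne0$ the equation reads
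\[
i\eta_1(\ms K-\kappa)\,\ms J\widehat V=\widehat F,\qquad\kappa=\frac{i\eps(1+i\eta_0)}{\eta_1}.
\]
Here $|\kappa|/|\mathrm{Im}\,\kappa|=|1+i\eta_0|$. By \eqref{eq:res2}, the equation has a solution, and
\[
(\eps+|\eta_1|)\,\|\widehat V\|_{\mc X^j}\lesssim|1+i\eta_0|^{\mu_j}\|\widehat F\|_{\mc Y^j}.
\]
Plancherel's theorem gives $\eps V\in\mc S^m$ and $\p_xV\in\mc S^m$. We take the real part of $V$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{s:proof}

\subsection{Construction of an approximate solution}\label{ss:approx}

\begin{prop}\label{p:approx}
There is a family $V^a$, vanishing on the walls, such that $V^a-\eps A\Phi\in\mc S^2$ and $\mc E(V^a)\in\mc S^m$ for all $m$.
\end{prop}

\begin{proof}
For $m=3,\frac72,4,\dots$ we construct $V_m$, vanishing on the walls, with
\begin{equation}\label{eq:induct}
V_m-\eps A\Phi\in\mc S^2,\qquad\mc E(V_m)\in\mc S^m,\qquad V_{m+1/2}-V_m\in\mc S^{m-1}.
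\end{equation}

\textbf{Step 1: the first corrector.} By Lemma \ref{l:coeff}, there are smooth functions $\Psi_1(z)$ and $\Psi_2(z)$, vanishing on the walls, such that
\[
\ms L\Psi_1=\alpha\ms J\Phi-\ms Q(\Phi,\Phi),\qquad\ms L\Psi_2=\beta\ms J\Phi-\ms D\Phi .
\]
Set $V_3=\eps A\Phi+\eps^2\big(\frac12A^2\,\Psi_1+\p_x^2A\,\Psi_2\big)$. In $\mc E(V_3)$, the term of order $\eps$ vanishes because $\ms L\Phi=0$. The coefficient of $\eps^2$ is $(\p_\tau A+\alpha A\p_xA+\beta\p_x^3A)\,\ms J\Phi=0$. So $\mc E(V_3)\in\mc S^3$.

\textbf{Step 2: the resonant correction.} Given $V_m$, let $B(\tau,x)$ solve
\[
\p_\tau B+\alpha\,\p_x(AB)+\beta\,\p_x^3B=-\frac{\ell(\mc E(V_m))}{\eps\,\ell(\ms J\Phi)},\qquad B|_{\tau=0}=0 .
\]
Then $B\in\mc S^{m-1}$. From \eqref{eq:E}, \eqref{eq:H}, \eqref{eq:prod} and $m\ge3$, we get $\mc E(V_m+B\Phi)-F\in\mc S^{m+1}$, where
\[
F=\mc E(V_m)+\eps\Big(\p_\tau B\;\ms J\Phi+\p_x(AB)\,\ms Q(\Phi,\Phi)+\p_x^3B\;\ms D\Phi\Big)\in\mc S^m .
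\]
By Lemma \ref{l:coeff} and the choice of $B$, we have $\ell(F)=0$.

\textbf{Step 3: the non-resonant correction.} Proposition \ref{p:nonres} gives $\widetilde V\in\mc T^m$ such that $\eps\ms J\p_\tau\widetilde V+\ms L\p_x\widetilde V=-F$. Put $V=V_m+B\Phi\in\mc S^1$ and $V_{m+1/2}=V+\widetilde V$. Modulo $\mc S^{m+1}$, the new residual $\mc E(V_{m+1/2})$ equals
\[
\ms Q(\widetilde V,\p_xV)+\ms Q(V+\widetilde V,\p_x\widetilde V)+\eps\ms D\p_x^3\widetilde V+\big(\ms H(V+\widetilde V)-\ms H(V)\big).
\]
By \eqref{eq:prod}, the first term belongs to $\mc S^{m+1/2}$. The next two belong to $\mc S^{m+1}$, because $\p_x\widetilde V\in\mc S^m$. So does the last, by \eqref{eq:H} and $\widetilde V\in\mc S^{m-1}$. This proves \eqref{eq:induct}.

\textbf{Step 4: summation.} As in Borel's lemma, set
\[
V^a=V_3+\sum_m\mathbf 1_{\{\eps\le\eps_m\}}(V_{m+1/2}-V_m),
\]
with $\eps_m\to0$ so fast that $V^a-V_m\in\mc S^{m-1}$ for every $m$. Then $\mc E(V^a)\in\mc S^{m-1}$ for every $m$.
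\end{proof}

We return to the time $t\in[0,T/\eps]$, and denote by $\rho^a$, $\psi^a$, $u^a$, $\omega^a$ and $G^a$ the quantities associated with $V^a$. The data of Theorem \ref{th:main} are
\[
(\rho_0^\eps,u_0^\eps):=(\rho^a,u^a)|_{t=0}.
\]
Put $R=(R_1,R_2)=\mc E(V^a)$ and $\mathbf R=\big(\int_0^zR_2,\,0\big)$. Since $\curl(\rho^aG^a-\mathbf R)=0$, there is a function $\pi^a$ such that $\rho^aG^a+\nabla\pi^a=\mathbf R$.

\subsection{Non-linear stability}

Fix $k\ge15$. Let $(\rho,u)$ be a smooth solution of \eqref{eq:euler}, with material derivative $D_t$. Set $W=(r,\tu)=(\rho-\rho^a,u-u^a)$ and write $\tu=\nabla^\perp\tp$, with $\tp\in H^1_0$. Then
\begin{equation}\label{eq:diff}
\left\{\begin{aligned}
&D_tr+\tu\cdot\nabla\rho^a=-R_1,\\
&\rho\,\Pi\big(D_t\tu+\tu\cdot\nabla u^a\big)+rG^a+\nabla q=-\mathbf R .
\end{aligned}\right.
\end{equation}
Let $m$ be a large integer, to be chosen in terms of $k$. We assume that $\|W(0)\|_{H^k}\le\eps^{2m}$. Let $t_*\in\,]0,T/\eps]$ be smaller than the lifespan, and put
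\[
E_p=\sup_{[0,t_*]}\|W\|_{H^p}\quad(0\le p\le k),\qquad E_{-1}=0 .
\]
We write $X\preceq Y$ when $X\le C\eps^{-\nu}Y$, with $\nu$ depending only on $k$ and $C$ independent of $t_*$. In particular, $\nu$ does not depend on $m$.

\begin{prop}\label{p:boot}
Let $m$ be large enough in terms of $k$, and $\eps$ small enough. If $E_k\le\eps^m$, then
\[
E_p\preceq\mc K_p:=E_{p-1}+\eps^{2m}\qquad\text{for }0\le p\le k .
\]
\end{prop}

\begin{proof}
For small $\eps$, the space-time derivatives of $R$ of order at most $k+1$ are bounded by $\eps^{2m}$ in $L^\infty_tL^2$. We call \emph{negligible} a term whose $L^\infty_tL^2$ norm is $\preceq\eps^{2m}$. By the Sobolev embedding, the product of two space derivatives of $(W,R)$, of orders at most $k$ and $k-2$, is negligible.

\medskip\noindent\textbf{Step 1: time derivatives and pressure.} The field $\mc L\tu=\nabla^\perp D_t\tp$ belongs to $L^2_\sigma$, and
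\[
\rho\Pi\mc L\tu+\nabla q=-\mathbf R-rG^a-\rho\Pi\big(\tu\cdot\nabla(u+u^a)\big).
\]
Lemma \ref{l:ell} and the first equation in \eqref{eq:diff} give
\begin{equation}\label{eq:low}
\|D_tW\|_{H^{p-1}}+\|\nabla q\|_{H^{p-1}}\preceq\mc K_p,\qquad1\le p\le k .
\end{equation}
In particular, $G-G^a=\Pi(D_t\tu+\tu\cdot\nabla u^a)$ satisfies $\|G-G^a\|_{H^{k-1}}\preceq\eps^m$.

Next, differentiate \eqref{eq:diff} $j-1$ times in $t$ and apply Lemma \ref{l:ell} to $\p_t^j\tu\in L^2_\sigma$. By induction, $\|\p_t^jW\|_{H^{k-j}}\preceq\eps^m$ for $j\le12$. For large $m$ this implies
\begin{equation}\label{eq:C12}
(\rho,\psi)=(\br,\bar\psi)+\eps A(\eps t,x)\,\Phi+O(\eps^2)\qquad\text{in }C^{12}([0,t_*]\times\overline\Omega).
\end{equation}

\medskip\noindent\textbf{Step 2: extension to an admissible flow.} Let $\mc F$ be a smooth function with $\mc F(\br)=\bar\psi$, and set $\Psi=\psi-\mc F(\rho)$. We have $\mc F'(\br)\br'=U$, so the terms of order $\eps$ cancel in $\Psi$. By \eqref{eq:C12}, $\Psi=O(\eps^2)$ in $C^{12}$. Moreover, $\Psi$ vanishes on the walls, and the mass equation reads
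\begin{equation}\label{eq:ext}
\p_t\rho+\{\rho,\Psi\}=0 .
\end{equation}
Extend $\Psi$ beyond $t=0$ and $t=t_*$ by its Taylor polynomials of degree $6$ in time, multiplied by fixed cut-offs. The extension is $O(\eps^2)$ in $C^6$, vanishes on the walls, and is supported in $-1\le t\le t_*+1$. Extend $\rho$ by solving \eqref{eq:ext}, and extend $\psi$ by $\psi=\mc F(\rho)+\Psi$.

Then $D_t\rho=0$ for all times, and $\p_t(\rho,\psi)=O(\eps^2)$ in $C^4$. Outside $[0,t_*]$, the pair $(\rho,\psi)$ differs from its value at the nearest endpoint by $O(\eps^2)$ in $C^4$. As $\curl(\rho G)$ vanishes on $[0,t_*]$, it is $O(\eps^2)$ in $C^1$ for all times. The extended flow is therefore $C_0$-admissible, with $C_0$ independent of $\eps$ and $t_*$.

\medskip\noindent\textbf{Step 3: derivatives along isopycnals.} Let $Z=\{\rho^a,\cdot\,\}$. The coefficients of $Z$ and all their derivatives are bounded uniformly in $\eps$. Since $\rho^a$ is constant on each wall, $Z$ is tangent to the walls. In addition,
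\begin{equation}\label{eq:DZ}
[D_t,Z]=\{D_t\rho^a,\cdot\,\}=\{R_1+\tu\cdot\nabla\rho^a,\,\cdot\,\}.
\end{equation}
Hence $[D_t,Z^p]W$ is negligible for $p\le k$.

Set $W_p=(Z^pr,\nabla^\perp Z^p\tp)$. Its second component belongs to $L^2_\sigma$, and differs from $Z^p\tu$ by derivatives of $\tu$ of order at most $p-1$. Applying $Z^p$ to \eqref{eq:diff}, we find that $W_p$ solves the system \eqref{eq:lin} linearised at $(\rho,u)$, with pressure $Z^pq$. The source consists of:
\begin{itemize}
\item derivatives of $W$, $D_tW$ and $\nabla q$ of order at most $p-1$, with bounded coefficients;
\item derivatives of $R$ and quadratic commutator terms, which are negligible by \eqref{eq:low} and \eqref{eq:DZ};
\item products of $W_p$ with $\nabla r$, $\nabla\tu$ or $G-G^a$, which arise when $(\nabla\rho^a,\nabla u^a,G^a)$ is replaced by $(\nabla\rho,\nabla u,G)$, and are negligible too.
\end{itemize}
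By \eqref{eq:low}, this source is $\preceq\mc K_p$ in $L^\infty_tL^2$. By Step 2 we may apply Theorem \ref{th:lin}. Since $e^{K\eps t_*}\le e^{KT}$, we obtain
\begin{equation}\label{eq:tang}
\sup_{[0,t_*]}\Big(\|Z^pr\|_{L^2}+\|\nabla Z^p\tp\|_{L^2}\Big)\preceq\mc K_p .
\end{equation}
This proves the proposition for $p=0$.

\medskip\noindent\textbf{Step 4: vertical derivatives.} Let $1\le p\le k$ and $\tilde\omega=\p_z^2\tp+\eps\p_x^2\tp$. With all norms taken in $L^\infty([0,t_*];L^2)$, define
\[
\ms r_j=\|\p_z^jZ^{p-j}r\|,\qquad\ms v_j=\|\p_z^jZ^{p+1-j}\tp\|,\qquad\ms w_j=\|\p_z^{j-1}Z^{p-j}\tilde\omega\|
\]
whenever the exponents are non-negative, and set $\ms w_0=0$. By \eqref{eq:tang}, $\ms r_0+\ms v_0+\ms v_1\preceq\mc K_p$.

The functions $\p_x\rho^a$ and $\p_zw^a$ are $O(\eps)$, and $|\p_z\rho^a|$ is bounded below. Hence
\begin{equation}\label{eq:Dz}
\p_x=O(1)Z+O(\eps)\p_z,\qquad[D_t,\p_z]=O(1)Z+O(\eps)\p_z-\p_z\tu\cdot\nabla,
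\end{equation}
where the bounds also hold for the derivatives of the coefficients.

The first equation in \eqref{eq:diff} is $D_tr=-Z\tp-R_1$. Apply $\p_z^jZ^{p-j}$ to it, with $1\le j\le p$. By \eqref{eq:DZ} and \eqref{eq:Dz}, the commutator with $D_t$ is
\[
O(\eps)\,\p_z^jZ^{p-j}r+O(1)\,\p_z^{j-1}Z^{p-j+1}r,
\]
up to terms $\preceq\mc K_p$. An $L^2$ estimate and Gr\"onwall's lemma on $[0,t_*]\subset[0,T/\eps]$ give
\begin{equation}\label{eq:ind1}
\ms r_j\preceq\ms r_{j-1}+\ms v_j+\mc K_p .
\end{equation}

Now take the curl of the second equation in \eqref{eq:diff}. Since $\curl(G-G^a)=D_t\tilde\omega+\tu\cdot\nabla\omega^a$, estimate \eqref{eq:low} yields
\[
\Big\|D_t\tilde\omega-\frac1{\rho^a}\big(G_2^a\,\p_xr-G_1^a\,\p_zr\big)\Big\|_{H^{p-1}}\preceq\mc K_p .
\]
Applying $\p_z^{j-1}Z^{p-j}$ and arguing as above, we get
\begin{equation}\label{eq:ind2}
\ms w_j\preceq\ms w_{j-1}+\ms r_j+\ms r_{j-1}+\mc K_p .
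\end{equation}

Finally, by \eqref{eq:Dz}, $\tilde\omega$ is the sum of $(1+O(\eps))\p_z^2\tp$ and of a combination of $\p_zZ\tp$, $Z^2\tp$ and $\nabla\tp$ with smooth bounded coefficients. Thus
\begin{equation}\label{eq:ind3}
\ms v_{j+1}\lesssim\ms w_j+\ms v_j+\ms v_{j-1}+E_{p-1}.
\end{equation}

We use \eqref{eq:ind1}, \eqref{eq:ind2} and \eqref{eq:ind3}, in this order, for $j=1,\dots,p$. This shows that all the $\ms r_j$ and $\ms v_j$ are $\preceq\mc K_p$. By \eqref{eq:Dz}, these quantities and $E_{p-1}$ control $E_p$.
\end{proof}

\subsection{End of the proof}

Applying Proposition \ref{p:boot} for $p=0,\dots,k$, we find $\nu=\nu(k)$ such that
\[
E_k\le\eps^m\quad\Longrightarrow\quad E_k\le C\eps^{2m-\nu}.
\]
Fix $m\ge\nu+2$, large enough for Proposition \ref{p:boot}, and set $\nu_k=2m$. For small $\eps$, the bound $E_k\le\eps^m$ then improves to $E_k\le\frac12\eps^m$. By \eqref{eq:data} and continuity in time, $\|W(t)\|_{H^k}\le\eps^m$ as long as the solution exists and $t\le T/\eps$. The continuation criterion of Section \ref{s:tools} shows that the solution exists on the whole interval $[0,T/\eps]$.

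Since $m\ge2$ and $V^a-\eps A\Phi\in\mc S^2$, estimate \eqref{eq:error} follows on returning to the original Galilean frame. Theorem \ref{th:main} is proved. \qed

\end{document}
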